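\documentclass[11pt,letterpaper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\rough}{rough}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\mart}{mart}
\DeclareMathOperator{\spn}{span}

\title{A Sublogarithmic Additive Integrality Gap for\\ Bin Packing with Polynomial Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In \emph{bin packing}, items with sizes in $(0,1]$ must be distributed over as few unit bins as
possible. The best known polynomial time algorithm, due to Hoberg and Rothvoss, rounds the
Gilmore--Gomory LP and uses $OPT+O(\log OPT)$ bins.

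We lower the additive term to $O(\log OPT/\log\log OPT)$ whenever different item sizes differ by at
least $1/\mathrm{poly}(OPT)$. This includes all integer instances whose bin capacity is polynomial in
$OPT$. For arbitrary item sizes we obtain the same bound for all capacities outside a set of inverse
polynomial measure. The new ingredient is a \emph{repair stage}: after rounding, we shift space between
the slots of individual bins. An entropy argument shows that a dual solution which resists such repairs
is, on almost all scales, either flat or concentrated, and in both cases it hardly sees the rounding
errors.
\end{abstract}

\section{Introduction}

\emph{Bin Packing} has served as a test case for approximation techniques since the analysis of greedy
heuristics by Johnson~\cite{J73}. It is strongly $\mathbf{NP}$-hard~\cite{GJ79}, so it stays hard when
sizes and capacity are polynomially bounded integers. Fernandez de la Vega and Lueker~\cite{FL81} gave
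an asymptotic approximation scheme, and Karmarkar and Karp~\cite{KK82} achieved the purely additive
guarantee $OPT+O(\log^2OPT)$. Three decades later, Rothvoss~\cite{R13} reduced the error to
$O(\log OPT\cdot\log\log OPT)$ with tools from discrepancy theory.

We write an instance as $(s,b)$, where $s_1,\dots,s_n\in(0,1]$ are the different sizes and $b_i$ is the
number of items of size $s_i$. The additive results all rest on the \emph{Gilmore--Gomory LP}~\cite{GG61}
\begin{equation}\label{eq:LP}
 OPT_f=\min\{\mathbf 1^Tx \mid Ax\ge b,\ x\ge \mathbf 0\},
\end{equation}
whose columns are the \emph{patterns} $p\in\mathbb Z^n_{\ge0}$ with $s^Tp\le1$. A basic solution of cost
at most $OPT_f+1$ can be found in polynomial time~\cite{KK82}. The strongest rounding result to date is
the following. We will also use it as a subroutine.

\begin{theorem}[Hoberg--Rothvoss~\cite{HR17}]\label{thm:HR}
A randomized algorithm packs any instance $(s,b)$ into $OPT_f+O(\log(2+OPT_f))$ bins, in expected time
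polynomial in $\sum_ib_i$.
\end{theorem}

Lower bounds have appeared only recently. A preprint of OpenAI~\cite{OAI26} shows that the additive gap
of \eqref{eq:LP} is unbounded, and Doron-Arad~\cite{DA26} obtains a gap of $\Omega(\log^*OPT)$ with three
items per bin.

There is a concrete obstacle below $\log OPT$. For \emph{3-partition} instances, where all sizes lie in
$(\frac14,\frac12)$, the bound $O(\log OPT)$ goes back to~\cite{KK82}. Eisenbrand, P\'alv\"olgyi and
Rothvoss~\cite{EPR13} related these instances to the discrepancy of three permutations, which can be
logarithmic by a theorem of Newman, Neiman and Nikolov~\cite{NNN12}. They deduced that a logarithmic loss
is unavoidable for algorithms that only buy patterns from the support of a given fractional solution and
pack the leftover items separately.

\subsection{Our contribution}

We get past the logarithm by changing the patterns after they have been bought. Logarithms are binary.
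For $\delta\in(0,1)$ put $\lambda:=\log(16+OPT_f/\delta)$.

\begin{theorem}\label{thm:main}
Let $(s,b)$ be an instance in which every interval $[t,t+\delta)$ contains at most $q$ different sizes.
A randomized algorithm packs it into
\[
 OPT_f+q+O\Big(\frac{\lambda}{\log\lambda}\Big)
\]
bins, in expected time polynomial in $\sum_ib_i$ and $1/\delta$. In particular, if different sizes differ
by at least $OPT_f^{-O(1)}$, then $OPT_f+O(\log OPT_f/\log\log OPT_f)$ bins suffice and the expected
running time is polynomial.
\end{theorem}

Neither the number of items per bin nor the smallest size is restricted. Integer instances with capacity
$M$ have $q=1$ for $\delta=1/M$. As far as we know, no sublogarithmic bound was known even for
3-partition with polynomially bounded integers.

Without any assumption on the sizes, the bound holds for nearly all capacities. Let $OPT_f(c)$ be the LP
value for bins of capacity $c$.

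\begin{theorem}\label{thm:cap}
For every instance $(s,b)$ and every $\delta\in(0,1)$ there is a set of capacities $c\in[1,2]$, of measure
at least $1-\delta$, for which one can pack the items into $OPT_f(c)+O(\lambda/\log\lambda)$ bins of
capacity $c$. The running time is as in Theorem~\ref{thm:main}.
\end{theorem}

We do not prove an $o(\log OPT)$ bound for all instances at a prescribed capacity. When many different
sizes lie superpolynomially close together, Theorem~\ref{thm:HR} remains the best bound we know. Thus we
do not refute Rothvoss' conjecture, stated in~\cite{HR17}, that the worst-case gap is logarithmic. We do
show that a gap of $\Omega(\log OPT)$ cannot be attained with polynomial precision. Our constants are
very large and we have not tried to optimize them.

Several ingredients are borrowed. Containers for small items are from~\cite{HR17}, and the treatment of
tiny items is from~\cite{FL81,KK82}. We use iterated rounding in the style of Beck and Fiala~\cite{BF81}
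and Bohus~\cite{B90}, the bitwise rounding of Lov\'asz, Spencer and Vesztergombi~\cite{LSV86}, and the
folklore coloring of two permutations along alternating cycles. The idea of making such cycles short is
related to short cycle decompositions~\cite{CGP18}. Adding up entropy over scales is a familiar device in
fractal geometry, see for example~\cite{HS12}.

\section{A round-and-repair mechanism}

We think of a bin as being divided into \emph{slots}, each of which can hold one item of at most its
size. For a weighted collection $x$ of such bins, let $|x|$ be the total weight. Every slot carries the
weight of its bin. The \emph{supply} $F_x(t)$ at a \emph{threshold} $t$ is the total weight of the slots
of size at least $t$. Matching items and slots in decreasing order gives the following standard fact.

\begin{observation}\label{obs:dom}
If for every $t>0$ at most $F_x(t)$ items have size at least $t$, then $OPT_f\le|x|$. If moreover $x$ is
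integral, then the items can be assigned to its slots.
\end{observation}

A \emph{move} of length $r$ replaces two slots $a,b$ of one bin by $a+r$ and $b-r$. It raises the supply
by one on $(a,a+r]$ and lowers it by one on $(b-r,b]$. For example, take capacity $100$ and the bins
$(30,30,40)$ and $(32,33,35)$. The items $28,32,32,33,35,40$ cannot be assigned, as the supply is one
short on $(30,32]$. But there is a surplus on $(28,30]$, and the move that turns the first bin into
$(32,28,40)$ transfers it to where it is needed.

Now for the formal setting. Let $M$ be a large enough integer, $L:=\log M$ and $k:=\lceil\log L\rceil+2$.
A \emph{$k$-pattern} is a $k$-tuple of integers, its slots, with sum at most $M$. For convenience slots
may be negative. Here is the main technical theorem.

\begin{theorem}\label{thm:round}
Let $x$ assign weights in $(0,1)$ to at most $M$ many $k$-patterns with nonnegative slots. In time
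polynomial in $M$ and the encoding length of $x$, one can find an integral collection $z$ of $k$-patterns,
with all slots at least $-M/k$, such that $|z|\le|x|+1$ and
\[
 F_z(t)\ge F_x(t)-O(L/\log L)\qquad\text{for all }t\in\mathbb Z .
\]
\end{theorem}

The algorithm has two parts.
\begin{enumerate}
\item[(I)] \emph{Rounding.} We make $x$ integral, working from fine to coarse scales. The supply may drop
by $L$ or more, but the error is structured. It is essentially a sum of functions that have mean zero on
an interval and vanish on a few \emph{protected} subintervals. Also, it only accumulates near bins that
were bought earlier and are suitable for moves.
\item[(II)] \emph{Repairing.} An LP finds fractional moves that cancel the error up to $L^{1-\Omega(1)}$.
Only $O(L/\log L)$ different lengths are used, and making the moves integral costs $O(1)$ per length.
\end{enumerate}
To see why (II) can work, consider a dual solution, that is, a nondecreasing value $Y(a)$ for slots of
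size $a$. If no move gains value and $Y$ is strictly convex at one slot of a bin, then it must be at
least as concave at \emph{two} other slots. On average, however, convexity and concavity balance. So $Y$
should be close to linear wherever its increase is spread out, and linear functions ignore errors of
mean zero. The places where the increase is concentrated will be protected.

Packing small items into containers turns Theorem~\ref{thm:round} into the next lemma. Its proof is in
Appendix~A.

\begin{lemma}\label{lem:integer}
An instance with at most $M$ items, whose sizes are multiples of $1/M$, can be packed into
$OPT_f+O(\log M/\log\log M)$ bins in expected time polynomial in $M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U:=\sum_is_ib_i\le OPT_f$. We may assume $U\ge2$. We may also assume $\delta\le1/U$, which changes
$\lambda$ by at most a constant factor. Items smaller than $1/U$ are added greedily at the very end. If
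this opens a new bin, then all bins but one are filled to $1-1/U$, so there are at most $U+3$ bins. Put
$M:=\lceil U/\delta\rceil$. At most $U^2\le M$ items remain.

Compute a basic solution of cost at most $OPT_f+1$ and buy its integral part. The fractional patterns are
linearly independent, so we can pick an item type from each of them, with no type picked twice. In each
pattern, shrink one slot of the picked type by $\delta$. This lowers the supply by at most $q$ at any
threshold, and we compensate by giving the $q$ largest unpacked items their own bins. Each fractional
pattern now has at most $U$ slots and free space $\delta\ge U/M$. So it stays feasible when all slots and
unpacked items are rounded up to multiples of $1/M$. Apply Observation~\ref{obs:dom} and
Lemma~\ref{lem:integer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Let $\xi:=\delta/(OPT_f+1)$. Since $OPT_f(c)$ is nonincreasing,
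\[
 \int_{1+\xi}^2\big(OPT_f(c-\xi)-OPT_f(c)\big)\,dc\le\xi\cdot OPT_f .
\]
Hence, outside a set of measure $\delta$, we have $c\ge1+\xi$ and $OPT_f(c-\xi)\le OPT_f(c)+1$. For such
$c$, let $U\ge2$ be as before, divide all sizes by $c$ and postpone the items smaller than $1/U$. There is
a fractional solution of cost at most $OPT_f(c)+1$ whose patterns have free space $\xi/2$. It survives
rounding the sizes up to multiples of $1/M$ for $M:=\lceil2U/\xi\rceil\ge U^2$, and
Lemma~\ref{lem:integer} applies.
\end{proof}

Section~\ref{sec:round} describes (I), Section~\ref{sec:protect} selects the protected intervals, and
Section~\ref{sec:moves} carries out (II). In these sections ``pattern'' means $k$-pattern, and $a,b,c$
denote slots.

\section{Rounding the fractional solution}\label{sec:round}

The notation $\tO$ hides powers of $\log L$. Let $N$ be the power of two in $[L^{1/200},2L^{1/200})$, and
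let $J$ be maximal with $N^J\le M/L$. Then $J=O(L/\log L)$. We also fix
\begin{gather*}
 D:=N\lceil L^{0.6}/N\rceil,\qquad R:=N^D,\qquad Q:=R^7,\qquad H:=\lceil L^6\rceil,\qquad d:=1400,\\
 h:=\lceil\log(H+1)\rceil,\qquad C:=20kh,\qquad E:=2(h+2)C .
\end{gather*}
Note that $C,E=\tO(1)$ and $N^d\ge L^7$.

An \emph{interval of level $j$} is a set $(iN^j,(i+1)N^j]\cap\mathbb Z$ with $i\in\mathbb Z$. For $j\ge1$
it has $N$ children of level $j-1$. A \emph{stretch} consists of $N$ consecutive levels starting at a
multiple of $N$. The \emph{base intervals} of an interval of level $j$ are its subintervals of level
$N\lfloor j/N\rfloor$. The interval is \emph{regular} if $j\bmod N\ge d$. In each regular interval, up to
four base intervals are declared \emph{protected}. This section works for any such choice.

We run \emph{phases} $i=0,1,\dots$ as long as $(i+2)D\le J$. There are $O(L^{0.4})$ of them, and phase $i$
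is responsible for the levels $iD\le j<(i+1)D$. At its start, all slots of fractional patterns are
multiples of $N^{iD}$. Its \emph{blocks} are the intervals of level $(i+1)D$, so a block contains $R$
possible slot sizes. A phase has three steps. None of them changes the total weight or increases the
number of fractional patterns.

\subsection*{Step 1: patterns with at most two light slots}

Two permutations have constant discrepancy. We need a version of this fact that tolerates many side
constraints.

\begin{lemma}\label{lem:two}
Given two linear orders on $m\le M$ elements and $\nu$ linear functionals on $\mathbb R^m$, one can
efficiently find $\chi\in[-1,1]^m$ with the following properties. The functionals and $\sum_e\chi_e$
vanish, every prefix sum in either order is at most $3$ in absolute value, and all but
$O(m/R+(\nu+1)R^4L)$ entries are $\pm1$.
\end{lemma}

\begin{proof}
We may assume that $m$ is even, by giving one element the value $0$. Match consecutive elements of the
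first order into \emph{pairs}, and consecutive elements of the second order into \emph{links}. Divide the
links into at most $m/R+1$ \emph{packets} of at most $R$ consecutive links. Pairs and links form
alternating cycles. We measure lengths and distances on them by counting pairs, and links on different
cycles have infinite distance. Call a cycle, and its links, \emph{long} if its length exceeds
$c_0R^4L$, where $c_0$ is a large constant.

To \emph{use} a packet means to rematch the four elements of two of its long links among themselves. This
never increases the number of long links. A packet is \emph{open} if it is unused and has at least two
long links. While more than $m/R^2$ packets are open, we proceed as follows.

\emph{Case 1: the long links of some open packet have pairwise distance less than $R^2$.} They lie on a
path of length less than $2R^2$. Rematch the first and the last of them so that the part in between closes
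into a cycle. From now on this packet has at most one long link.

\emph{Case 2: every open packet has two long links at distance at least $R^2$.} Greedily select open
packets, and two such links in each, so that all selected links have pairwise distance at least $R^2$. One
selection rules out at most $4R^2$ packets, so we select $n'\ge m/(4R^4)$ packets. Deleting the selected
links creates $2n'$ paths, each of length at least $R^2$. At least $\frac32n'$ of them have length at most
$m/n'\le4R^4$. View these as the edges of a multigraph on the selected packets. Its average degree is at
least $3$, so it has a cycle with $j=O(L)$ edges by the Moore bound~\cite{AHL02} (loops and parallel edges
count as cycles). Use these $j$ packets to close the $j$ paths into one alternating cycle. This cycle is
not long and has at least $jR^2$ links.

Consequently at most $m/R^2$ packets are ever used in Case 2. In the end, the number of long links is at
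most $R\cdot2m/R^2+m/R+1$. Set $\chi=0$ on the long cycles. On each other cycle let $\chi$ be an
alternating sign vector times a coefficient in $[-1,1]$. Choose the coefficients as a vertex of the
polytope on which the functionals vanish. Then at most $\nu$ of them differ from $\pm1$. Finally, $\chi$
sums to zero on every pair and link, and a prefix splits at most one pair or three links.
\end{proof}

Step 1 proceeds in rounds. Suppose that $m$ fractional patterns are left. A slot is \emph{light} if its
block contains at most $Q$ slots of these $m$ patterns. Patterns with at least three light slots are put
aside for Step 2, and these slots keep the label light. If $m\le Q/k$, this removes all patterns.
Otherwise we apply the next lemma to the rest.

\begin{lemma}\label{lem:oneround}
If $m>Q/k$, the patterns with at most two light slots can be reweighted so that at most $m/\sqrt R$ of them
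stay fractional. The total weight is preserved and the supply changes by $O(1)$.
\end{lemma}

\begin{proof}
Designate a first and a second slot in each pattern, including all light ones. Their sizes define two
orders. The other slots take only $\nu\le Rkm/Q$ different sizes, and for each such size their total weight
is a functional.

Round each weight down to a multiple of $1/R$ and move the difference to a \emph{remainder}. For
$j=\log R,\dots,1$, apply Lemma~\ref{lem:two} to the patterns whose weight is an odd multiple of $2^{-j}$,
and add $2^{-j}\chi$ to their weights. Where $\chi_p\ne\pm1$, move the amount $2^{-j}(1+\chi_p)$ to the
remainder. The weights outside the remainder end up integral, and the supply has changed by
$\sum_jO(2^{-j})=O(1)$. The remainder has total weight $O(m/R+(\nu+1)R^4L)=O(m/R)$.

Sort the slots of the remainder and cut them into $O(km/R)$ consecutive groups of weight $O(1)$. Replace
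the remainder by a basic nonnegative solution with the same group weights, and buy its integral part.
Again the supply changes by $O(1)$. The total weight is preserved because every pattern has exactly $k$
slots.
\end{proof}

So there are $O(L^{0.4})$ rounds in a phase, and Step 1 loses $O(L^{0.8})$ supply over all phases. Among
the patterns put aside in one phase, \emph{each block contains at most $LQ$ light slots}.

\subsection*{Step 2: a walk with guards}

A pattern that was put aside, and each of its slots, is \emph{active} until its weight reaches $0$ or $1$
or it is \emph{retired}. Only active weights will change. Whenever a block contains between $1$ and $C$
active slots, we retire all patterns that own one of them, and \emph{mark} one such slot in each of these
patterns. Thus a block receives at most $C$ marks.

A \emph{guard} can be installed on a sorted list of active slots of total weight at most $H$. We cut the
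list into $2^h$ consecutive, possibly empty, pieces of weight at most $2$ and build a complete binary tree
on them. The guard requires the total weight of a node to stay constant as long as its parent holds more
than $C$ active slots.

\begin{lemma}\label{lem:guard}
A guard holding $n'$ active slots imposes at most $2hn'/C$ equations. Between any two moments at which it
is in place, the weight of any prefix or suffix of its list changes by at most $E$.
\end{lemma}

\begin{proof}
At each depth, at most $n'/C$ nodes hold more than $C$ active slots. A node is released only when it holds
at most $C$ active slots, so the weight of each non-root node stays within $C$ of its initial value. A
prefix or suffix consists of at most $h$ such nodes and a part of a leaf, whose weight stays in $[0,C+2]$.
So its weight stays within $(h+1)C+2\le E/2$ of the initial value.
\end{proof}

Consider the intervals with level between $iD$ and $(i+1)D$ that have level $iD$ or contain at most $H$
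active slots. The maximal ones are the current \emph{windows}. They partition $\mathbb Z$ and only merge
over time. We impose the following equations on changes of the weights.
\begin{enumerate}
\item[(1)] In each window, the total weight of the slots and the weighted sum of their sizes stay constant.
\item[(2)] For each regular window $W$ and each protected base interval $I$ of $W$, the weight of the slots
in $W$ to the right of $I$ stays constant.
\item[(3)] Each window of level above $iD$ has a guard on its active slots, installed when it becomes a
window and removed when it ceases to be one.
\item[(4)] Each base interval $I$ of a regular window has a guard on its active slots. The same guard is
kept as long as $I$ is a base interval of the window containing it.
\item[(5)] Throughout Step 2, each block has a guard on the longest initial part of its sorted slots that
had weight at most $H$ at the start.
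\end{enumerate}
Suppose that $m>0$ patterns are active and none is due to retire. A slot belongs to at most three guards,
so the guards give at most $6hkm/C=0.3m$ equations. Blocks that are windows give at most $2km/C\le0.1m$
nontrivial equations of type (1), and they are not regular. Any other window has a parent with more than
$H$ active slots. There are at most $NDkm/H$ such windows, each with at most six equations of types (1)
and (2). In total we have fewer than $m$ equations. So we can change the active weights along a nonzero
solution until one of them reaches $0$ or $1$. We repeat this until no pattern is active.

The patterns that reach weight $1$ in Step 2 are bought and called \emph{helpers}. A threshold $t$ is
\emph{covered} in this phase if at least $H$ slots of this phase's helpers lie in the block of $t$ and are
smaller than $t$.

\subsection*{Step 3: passing to the coarser grid}

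In each retired pattern, raise all slots to the right ends of their blocks. Then lower the marked slot by
$k$ block lengths. The sum of the slots does not increase, and the pattern is ready for the next phase.
The lowering costs at most $kC$ supply at any threshold.

\medskip
We now record the errors. Let $W$ be regular and $t\in W$. Let $e_W^\circ(t)$ be the decrease of the supply
at $t$ during the time in which $W$ is a window. By (1), this is the decrease in the weight of the slots in
$W\cap[t,\infty)$. Let $e_W(t)$ be the corresponding decrease for the slots in $W$ to the right of the base
interval of $t$. Both functions are zero if $W$ never becomes a window. They have these properties.
\begin{enumerate}
\item[(A)] We have $|e_W|,|e^\circ_W|\le E$ and $\sum_{t\in W}e^\circ_W(t)=0$, and $e_W$ vanishes on the
protected base intervals of $W$. On all but $H$ of the $N^d$ subintervals that lie $d$ levels below $W$,
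the two functions are constant and equal.
\item[(B)] Steps 2 and 3 of a phase lower the supply at $t$ by at most $\tO(D/N)+\sum_We_W(t)$, summed over
the regular intervals $W\ni t$ of this phase.
\item[(C)] If $t$ is not covered in the phase, they lower the supply at $t$ by at most $\tO(1)$.
\end{enumerate}
Property (A) follows from (1)--(3), since at most $H$ of the subintervals contain an active slot. For (B),
windows of level $iD$ contain a single slot size and cause no error. There are $O(D/N)$ other non-regular
windows containing $t$, and each contributes at most $E$. Within one stretch, the regular windows
containing $t$ follow each other in time and share the base interval of $t$. So by (4), the differences
$e^\circ_W(t)-e_W(t)$ add up to at most $E$ per stretch.

For (C), note that the weight in the block of $t$ is preserved until the marked slots are lowered. Just
before that, the only slots of positive weight below $t$ in this block belong to helpers, so they weigh
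less than $H$. If the weight below $t$ was at least $H$ at the start of Step 2, then no supply has been
lost. Otherwise the guard (5) bounds the loss by $E$.

After the last phase, the fractional patterns have only $2^{\tO(L^{0.6})}$ different slot sizes. We pass to
a basic solution with the same weight on each size and buy its integral part. While $m\ge2$ patterns are
fractional, cut their sorted slots into $\lceil m/2\rceil$ groups of at most $2k$ slots and pass to a
vertex solution in $[0,1]^m$ with the same group weights. This leaves at most $\lceil m/2\rceil$ fractional
patterns and costs at most $2k$ supply. A last fractional pattern is bought. These final steps cost
$\tO(L^{0.6})$ supply.

Let $z_0$ be the resulting integral solution and put $\loss(t):=F_x(t)-F_{z_0}(t)$. We have
$|x|\le|z_0|\le|x|+1$. Each slot has moved by $O(kM/L)$ in total. So all slots lie in $[-M/k,2M]$, even
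after one more move of length at most $N^J$. It therefore suffices to consider thresholds in
$T:=(-M',M']\cap\mathbb Z$, where $M'$ is the least power of $N$ with $M'\ge3M$.

Group the phases into \emph{epochs} of $\lceil L^{0.3}\rceil$ consecutive phases, the last one possibly
shorter. There are $O(L^{0.1})$ epochs with $O(L^{0.9})$ levels each. For an epoch $\mathcal E$, let
$S_{\mathcal E}$ be the set of thresholds that were covered in some phase before $\mathcal E$. Let
$\mathcal W_{\mathcal E}$ be the set of regular intervals in $T$ whose level belongs to $\mathcal E$.

\begin{lemma}\label{lem:loss}
For every $t\in T$ we have $\loss(t)\le\tO(L)$ and
\[
 \loss(t)\le\tO(L/N)+\sum_{\mathcal E:\ t\in S_{\mathcal E}}\ \sum_{W\in\mathcal W_{\mathcal E}:\ t\in W}e_W(t).
\]
\end{lemma}

\begin{proof}
Use (C) before the epoch in which $t$ is first covered. By (A) and (B), that epoch costs $\tO(L^{0.9})$. Use
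(B) afterwards. Step 1 and the final steps add $O(L^{0.8})$. The first bound follows from the second.
\end{proof}

\section{Choosing the protected intervals}\label{sec:protect}

The protected intervals of an epoch are chosen when it begins. Fix an epoch and write $S$ and $\mathcal W$
for $S_{\mathcal E}$ and $\mathcal W_{\mathcal E}$. In this section, helpers are those of earlier epochs.
The numbers $N^0,\dots,N^J$ are called \emph{lengths}.

For a probability vector $y$ on $T$, let $y_S$ be its restriction to $S$. Let $Y(a):=y(\{t\le a\})$ for
integers $a$, interpolated linearly in between, and put
\[
 f_r(a):=Y(a+r)-Y(a),\qquad g_r(a):=Y(a)-Y(a-r),\qquad \kappa_r:=f_r-g_r .
\]
Let $\mathcal K$ be the polytope of pairs $(y,v)$, where $v_p\ge0$ for each helper $p$, $\sum_pv_p\le L^4$,
and
\begin{equation}\label{eq:dual}
 f_r(a)\le g_r(b)+v_p\qquad\text{for every length $r$ and any two slots $a,b$ of $p$.}
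\end{equation}
In words, no move on $p$ gains more than $v_p$.

We first need an upper bound on $|\kappa_r|$ that is \emph{concave} on $\mathcal K$. A \emph{triple}
$\tau=\{a,b,c\}$ consists of three slots of one helper $p$. By \eqref{eq:dual},
$\kappa_r(a)+\kappa_r(b)\le2v_p$, and likewise for the other two pairs. Hence
\[
 |\kappa_r(a)|\le\Sigma_r(\tau):=4v_p-\kappa_r(a)-\kappa_r(b)-\kappa_r(c).
\]
The function $\kappa_r+2Y$ is nondecreasing. So for every $t$,
\[
 |\kappa_r(t)|\le K_r(t):=\min\big\{\Sigma_r(\tau)+\Sigma_r(\tau')+2(Y(a')-Y(a))\ \big|\ a\in\tau,\ a'\in\tau',\ a\le t\le a'\big\},
\]
where $\min\emptyset=\infty$. For an interval $V$ whose children have length $r$, define
$\rough(V):=N\sum_tK_r(t)$, summed over the right endpoints $t$ of its first $N-1$ children. For a measure
$\mu$, define $\dev(\mu,V):=\sum_{V'}|\mu(V')-\mu(V)/N|$, summed over the children $V'$. The masses of
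adjacent children differ by $\kappa_r(t)$, so
\begin{equation}\label{eq:dev}
 \dev(y,V)\le\rough(V).
\end{equation}
Finally, for $W\in\mathcal W$ put
\[
 \Phi(W):=\sum_V\min\{y_S(V),\rough(V)\},
\]
summed over the intervals $V\subseteq W$ that lie fewer than $d$ levels below $W$. This is a concave
function of $(y,v)$. The goal of this section is the following lemma.

\begin{lemma}[Protection]\label{lem:protect}
In time polynomial in $M$ one can choose for each $W\in\mathcal W$ a union $P_W$ of at most four base
intervals such that, for all $(y,v)\in\mathcal K$,
\[
 \sum_{W\in\mathcal W}\min\{\Phi(W),\,y_S(W\setminus P_W)\}\le\tO(L^{0.9}/N).
\]
\end{lemma}

Let $B$ be the power of two in $[L^5,2L^5)$ and put
\[
 \ell:=\lceil2\log L\rceil+2,\qquad G:=B^{\ell+2},\qquad \Lambda:=N^2,\qquad\varepsilon:=N^{-3}.
\]
Note that $\log G=\tO(1)$, and that all levels of the epoch are at most $J-D\le J-3\Lambda$. Call an
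interval $V$ \emph{growing} if its ancestor $2\Lambda$ levels up has mass at least $G\cdot y(V)$. Call it
\emph{flat} if $\rough(V)\le96\,y(V)/N$.

\begin{lemma}[Flatness]\label{lem:flat}
Let $(y,v)\in\mathcal K$ with $y>0$ on $T$. Consider the intervals $V\subseteq T$ on the levels of the epoch
other than its lowest level. The sum of $y_S(V)$ over those that are growing but not flat is
$\tO(L^{0.85})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:protect}]
We first show that every $(y,v)\in\mathcal K$ satisfies
\begin{equation}\label{eq:game}
 \sum_{W\in\mathcal W}\min\Big\{\Phi(W),\ \min_Iy_S(W\setminus I)\Big\}\le\tO(L^{0.9}/N),
\end{equation}
where $I$ ranges over the base intervals of $W$. The uniform vector with $v=0$ lies in $\mathcal K$, so by
continuity we may assume $y>0$.

Call $W$ \emph{slow} if its ancestor $\Lambda$ levels up has mass less than $G\cdot y(W)$. If $W$ is not
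slow, then all intervals in the sum $\Phi(W)$ are growing. An interval occurs in at most $d$ such sums, and
the flat intervals of one level have total roughness at most $96/N$. By Lemma~\ref{lem:flat}, the intervals
$W$ that are not slow contribute $O(L^{0.9}/N)+\tO(L^{0.85})=O(L^{0.9}/N)$.

For slow $W$ take the base interval $I$ of largest mass. Fix $t$, and call a level \emph{costly} if $t$ lies
in $W\setminus I$ for a slow $W\in\mathcal W$ of this level. In that case the base interval of $t$ has mass
at most $y(W)/2$. Divide the epoch into ranges of $N$ stretches, that is, of $\Lambda$ levels. From the
first costly level of a range to the end of the range, the mass of the interval containing $t$ grows by a
factor less than $G$. It doubles in every later stretch that has a costly level. So a range has at most
$N(1+\log G)$ costly levels, and the epoch has $\tO(L^{0.9}/N)$. Averaging over $t$ proves \eqref{eq:game}.

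Maximizing the left side of \eqref{eq:game} over $\mathcal K$ is a linear program of polynomial size. Its
optimal multipliers give, for each $W$, numbers $\alpha_W,\beta_{W,I}\ge0$ with
$\alpha_W+\sum_I\beta_{W,I}=1$ such that, on all of $\mathcal K$,
\[
 \sum_{W\in\mathcal W}\Big(\alpha_W\Phi(W)+\sum_I\beta_{W,I}\,y_S(W\setminus I)\Big)\le\tO(L^{0.9}/N).
\]
Let $P_W$ be the union of the $I$ with $\beta_{W,I}\ge\frac14$. If $\alpha_W\ge\frac12$, the term of $W$ is
at least $\frac12\Phi(W)$. Otherwise it is at least $\frac14y_S(W\setminus P_W)$.
\end{proof}

The rest of the section proves Lemma~\ref{lem:flat}. Call a level as in that lemma \emph{bad} for $t$ if
the interval of this level containing $t$ is growing but not flat. We must bound the number of bad levels,
summed over $t\in S$ with weights $y(t)$.

\paragraph{Selecting triples.}
Partition $S$ into \emph{groups}. A group $\gamma$ consists of the thresholds in one block of one earlier
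phase that were first covered in that phase. The $H$ smallest slots of that phase's helpers in this block
lie below all of $\gamma$. Among them pick a slot $a$ whose helper $p$ has the smallest $v_p$, and write
$v_\gamma:=v_p$. Complete $a$ to a triple with two other slots $b,c$ of $p$ that are light. We call $a$ the
\emph{source} and $b,c$ the \emph{partners}. On the levels in question, $a$ and all of $\gamma$ lie in a
common interval, so the bad levels depend only on the group.

Each slot is a candidate for at most one group, so $\sum_\gamma v_\gamma\le kL^4/H\le k/L^2$. Discard the
groups with $v_\gamma>y(\gamma)/2$ or $y(\gamma)<1/(L|T|)$. Classify the others by their phase and by the
power of two $w$ with $w\le y(\gamma)<2w$. There are $O(L^2)$ classes, and we discard those of mass less
than $L^{-3}$. The discarded mass is $O(1/L)$ and contributes $O(1)$ to our sum. It remains to show that
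\emph{in each remaining class, the average number of bad levels of a group is $\tO(L^{0.85})$.}

Fix a class with $n'\ge1/(2wL^3)$ groups, and let $r_0$ be the block length of its phase. From now on,
triples are the $n'$ triples of this class. By \eqref{eq:dual} each of them satisfies
\begin{equation}\label{eq:base}
 v_\gamma\le w,\qquad f_{r_0}(a)\ge w,\qquad g_{r_0}(b),\,g_{r_0}(c)\ge w/2 .
\end{equation}

\paragraph{The slots are evenly spread on most scales.}
Since $y>0$, we can identify a position $a\in[-M',M']$ with its quantile $u=Y(a)\in[0,1]$. We regard $f_r$
and $g_r$ as functions of $u$. A \emph{segment} is a half-open dyadic subinterval $A$ of $[0,1)$. We write
$|A|$ for its measure and $\spn(A)$ for the measure of its preimage in $[-M',M']$. Let $\rho$ be the
distribution of the quantile of a random slot of a random triple.

By \eqref{eq:base}, the sources in a segment of measure $w/2$ are less than $r_0$ apart, and so are the
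partners. Two blocks contain at most two sources and $2LQ$ light slots, and a light slot occurs in at most
$k$ triples. Hence $\rho(A)\le O(kL^4Q)\cdot|A|$ whenever $|A|\ge w$. So the relative entropies
\[
 \mathcal D_j:=\sum_{|A|=2^{-j}}\rho(A)\ln\frac{\rho(A)}{|A|}\qquad(2^{-j}\ge w)
\]
form a nondecreasing sequence between $0$ and $\tO(L^{0.6})$.

Below, $\theta$ ranges over the $O(L)$ powers of two in $[Bw,B^{-\ell-1}]$. Given $\theta$, let $A_i(u)$ be
the segment of measure $B^i\theta$ containing $u$, for $1\le i\le\ell+1$. Segments of measure $\theta/B$ are
\emph{cells}. Let $\rho_\theta$ arise from $\rho$ by spreading the mass of each segment of measure
$B^{\ell+1}\theta$ uniformly over it. Let $\Delta_\theta$ be the sum of $|\rho(A)-\rho_\theta(A)|$ over all
cells $A$. On the cells, the relative entropy of $\rho$ with respect to $\rho_\theta$ is
$\mathcal D_{j+\log G}-\mathcal D_j$, where $2^{-j}=B^{\ell+1}\theta$. Pinsker's inequality and telescoping
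give $\sum_\theta\Delta_\theta^2=\tO(L^{0.6})$. By Cauchy--Schwarz,
\begin{equation}\label{eq:spread}
 \sum_\theta\Delta_\theta=\tO(L^{0.8}).
\end{equation}

Call $u$ \emph{typical} for $\theta$ if the following hold for all $1\le i\le\ell+1$.
\begin{enumerate}
\item[(T1)] The distance from $u$ to the ends of $A_i(u)$ is at least $B^i\theta/L$.
\item[(T2)] For each length $r$, if one of $f_r(u),g_r(u)$ is at least $B^i\theta/(2L)$, then both are at
least $B^{i-1}\theta$.
\end{enumerate}
Fix $i$ and $r$. Suppose that $u<u'$ both violate (T2) with $g_r$ large, and that
$u'-u\le B^i\theta/(2L)$. As $g_r(u')\ge u'-u$, their positions are at most $r$ apart. Hence
$u'-u\le f_r(u)<B^{i-1}\theta$. The case of large $f_r$ is symmetric. So within a segment of measure
$B^i\theta$, the violators lie in $O(L)$ real intervals of measure $B^{i-1}\theta$. Sum over $r$ and $i$ and
include (T1). The cells that contain an atypical point then have $\rho_\theta$-measure $O(\ell/L)$. Thus
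\begin{equation}\label{eq:typical}
 \sum_\theta\rho(\text{not typical for }\theta)=\tO(L^{0.8}).
\end{equation}

\paragraph{Convexity against concavity.}
Given $\theta$, we measure concavity by
\[
 \psi_r(u):=\frac{\min\{g_r(u),\theta\}-\min\{f_r(u),\theta\}}{\theta}\in[-1,1].
\]
For $1\le i\le\ell$, a length $r\le N^{J-3\Lambda}$ is \emph{$i$-relevant} at $u$ if
$r<\spn(A_i(u))\le N^{3\Lambda-i}r$. At most $3\Lambda$ lengths are $i$-relevant at a point. With
$\psi^\pm:=\max\{\pm\psi,0\}$, define
\[
 Z_i^\pm:=\sum_\theta\int\sum_{r\ i\text{-relevant at }u}\psi_r^\pm(u)\;d\rho(u).
\]

\begin{claim}\label{cl:balance}
For $1\le i\le\ell$ we have $Z_i^+\le Z_i^-+\tO(\Lambda L^{0.8})$.
\end{claim}

\begin{proof}
Fix $\theta$, $r$ and a segment $A$ of measure $B^i\theta$. Relevance is constant on $A$, and $\rho_\theta$
is uniform on $A$. For $\zeta>0$, the set $\{g_r\ge\zeta\}$ is the translate of $\{f_r\ge\zeta\}$ by
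$\zeta$. So their intersections with $A$ differ in measure by at most $\zeta$. Integrating over
$\zeta\in(0,\theta)$ gives $|\int_A\psi_r\,du|\le\theta\le|A|/B$.

The functions $u+\min\{f_r(u),\theta\}$ and $u-\min\{g_r(u),\theta\}$ are nondecreasing. So $\psi_r$ has
total variation at most $6|A|/\theta$ on $A$, and its average oscillation on a cell of $A$ is at most $6/B$.
Comparing $\rho$ with $\rho_\theta$ cell by cell, we see that $\theta$ contributes at most
$3\Lambda(\Delta_\theta+7/B)$ to $Z_i^+-Z_i^-$. Now use \eqref{eq:spread}.
\end{proof}

\begin{claim}\label{cl:relevant}
Let $2\le i\le\ell$. Suppose that all slots of a triple are typical and that $r$ is $i$-relevant at one of
them. Then at each of the three slots, $r$ is $(i-1)$-relevant or $\psi_r=0$.
\end{claim}

\begin{proof}
Let $r$ be $i$-relevant at the slot $u$ and put $r':=N^{3\Lambda-i}r$, which is a length. Then
$\spn(A_{i-1}(u))\le\spn(A_i(u))\le r'$, and (T1) gives $f_{r'}(u)\ge B^i\theta/L$. For another slot $u'$ of
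the triple, \eqref{eq:dual} and \eqref{eq:base} give $g_{r'}(u')\ge B^i\theta/(2L)$. By (T2),
$\spn(A_{i-1}(u'))\le2r'\le Nr'$. So the upper bound required for $(i-1)$-relevance holds at all three
slots. If the lower bound fails at one of them, then $f_r,g_r\ge\theta$ there by (T1), and $\psi_r=0$.
\end{proof}

Here is where we need three slots. Inequality \eqref{eq:dual} survives truncation at $\theta$. So any two of
the three values of $\psi_r$ on a triple have sum at least $-2w/\theta\ge-2/B$. Comparing the smallest value
with each of the other two, we get
\[
 \sum_{u\in\tau}\psi_r^-(u)\le\frac12\sum_{u\in\tau}\psi_r^+(u)+\frac4B .
\]
Together with \eqref{eq:typical} and the two claims, this yields for $2\le i\le\ell$
\[
 Z_i^-\le\tfrac12Z_{i-1}^++\tO(\Lambda L^{0.8})\le\tfrac12Z_{i-1}^-+\tO(\Lambda L^{0.8}).
\]
Trivially $Z_1^-=O(\Lambda L)\le L^2$. By the choice of $\ell$ and Claim~\ref{cl:balance},
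\begin{equation}\label{eq:Z}
 Z^+_{\ell-1}+Z^-_{\ell-1}=\tO(\Lambda L^{0.8}).
\end{equation}

\paragraph{From symmetry to flatness.}
Call a triple \emph{good} for $\theta$ if its slots are typical and
$\sum_{u\in\tau}|\psi_r(u)|\le\varepsilon$ for every $r$ that is $\ell$-relevant at one of them. Let
$\pi_\theta$ be the fraction of triples that are not good. By \eqref{eq:typical},
Claim~\ref{cl:relevant}, \eqref{eq:Z} and Markov's inequality,
$\sum_\theta\pi_\theta=\tO(\Lambda L^{0.8}/\varepsilon)$.

A \emph{hole} is a segment of measure $\varepsilon\theta$ that contains no slot of a good triple. Holes are
unions of cells, so their total $\rho_\theta$-measure is at most $\pi_\theta+\Delta_\theta$. Call $u$
\emph{safe} for $\theta$ if it is typical and no hole lies within distance $\theta$. For typical $u$, such a
hole would lie in $A_\ell(u)$, on which $\rho_\theta$ is uniform. So the typical unsafe points are covered by
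cells of $\rho_\theta$-measure $O((\pi_\theta+\Delta_\theta)/\varepsilon)$. Therefore
\begin{equation}\label{eq:safe}
 \sum_\theta\rho(\text{not safe for }\theta)=\tO(\Lambda L^{0.8}/\varepsilon^2).
\end{equation}

\begin{claim}\label{cl:flat}
Let $V$ be a growing interval on a level of the epoch that contains a source $a$ and has $y(V)\ge Bw$. Let
$\theta$ be the power of two in $[4y(V),8y(V))$. If $u=Y(a)$ is safe for $\theta$, then $V$ is flat.
\end{claim}

\begin{proof}
As $y(V)\le1/G$, the value $\theta$ is in our range. Let $r$ be the length of the children of $V$. By (T1),
$A_\ell(u)$ contains the quantiles of all of $V$, so its span exceeds $r$. The ancestor of $V$ that lies
$2\Lambda$ levels up has length $r':=N^{2\Lambda+1}r$, so $f_{r'}(u)+g_{r'}(u)\ge G\theta/8$. By (T2) with
$i=\ell+1$ we get $\spn(A_\ell(u))\le2r'\le N^{3\Lambda-\ell}r$. Thus $r$ is $\ell$-relevant on $A_\ell(u)$.

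Let $t$ be the right endpoint of one of the first $N-1$ children. Then $f_r(t)$, $g_r(t)$ and $|Y(t)-u|$ are
at most $\theta/4$. Since $u$ is safe, there are slots $a_1\le t\le a_2$ of good triples $\tau_1,\tau_2$ whose
quantiles are within $2\varepsilon\theta$ of $Y(t)$. They lie in $A_\ell(u)$, and both $f_r(a_1)$ and
$g_r(a_2)$ are at most $\theta/4+2\varepsilon\theta$. As $|\psi_r|\le\varepsilon$ at $a_1$ and $a_2$, both
$f_r$ and $g_r$ are at most $\theta/3$ there. At the other slots of $\tau_1,\tau_2$, inequality
\eqref{eq:dual} gives $f_r\le\theta/2$, and then $|\psi_r|\le\varepsilon$ gives $g_r<\theta$. So no
truncation takes place, and $\Sigma_r(\tau_1),\Sigma_r(\tau_2)\le\varepsilon\theta+4w\le2\varepsilon\theta$.
It follows that $K_r(t)\le12\varepsilon\theta$ and $\rough(V)\le12N^2\varepsilon\theta\le96\,y(V)/N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Follow the intervals containing a group upwards through the levels. Their masses are at least $w$, and
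$2\Lambda$ levels after a growing interval the mass has increased by a factor of at least $G\ge B$. So at
most $2\Lambda$ growing intervals have mass below $Bw$, and at most $2\Lambda$ of them lead to the same
$\theta$ in Claim~\ref{cl:flat}. The sources carry a third of $\rho$. By \eqref{eq:safe}, the average number
of bad levels in the class is at most
\[
 2\Lambda+6\Lambda\cdot\tO(\Lambda L^{0.8}/\varepsilon^2)=\tO(N^{10}L^{0.8})=\tO(L^{0.85}).\qedhere
\]
\end{proof}

\section{Applying the moves}\label{sec:moves}

We run Section~\ref{sec:round} with the protected intervals from Lemma~\ref{lem:protect}. Now we allow moves
on all helpers, with the lengths $N^0,\dots,N^J$. A move with a fractional weight changes the supply in
proportion. Put $\eta:=1/\lceil L^2\rceil$.

\begin{lemma}\label{lem:fracmoves}
One can compute nonnegative weights for the moves, of total at most $\eta$ per helper, whose net effect on
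the supply at each $t\in T$ is at least $\loss(t)-\tO(L/N)$.
\end{lemma}

\begin{proof}
For a probability vector $y$ on $T$, let $v_p\ge0$ be the least number satisfying \eqref{eq:dual}. By LP
duality it suffices to show that every $y$ satisfies
\[
 \langle y,\loss\rangle\le\tO(L/N)+\eta\sum_pv_p .
\]
If $\sum_pv_p>L^4$, this follows from $\loss\le\tO(L)$. Otherwise $(y,v)$, restricted to the earlier helpers,
lies in the polytope $\mathcal K$ of every epoch. By Lemma~\ref{lem:loss} it is enough to prove
$\sum_{W\in\mathcal W}\langle y_S,e_W\rangle\le\tO(L^{0.9}/N)$ for each epoch.

For an interval $V$, let
\[
 \mart(V):=\sum_{V'}\Big|y_S(V')-y(V')\frac{y_S(V)}{y(V)}\Big|,
\]
summed over its children, with $\mart(V):=0$ if $y(V)=0$. The sum of $\mart(V)$ over one level is the
$L_1(y)$-norm of a martingale difference of the indicator of $S$. The squared $L_2(y)$-norms of these
differences add up to at most $1$. So the sum of $\mart(V)$ over all levels of the epoch is $O(L^{0.45})$. By
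\eqref{eq:dev},
\[
 \dev(y_S,V)\le\min\{2y_S(V),\ \rough(V)+\mart(V)\}.
\]

Fix $W\in\mathcal W$ and let $\bar y$ be the uniform measure on $W$ of total mass $y_S(W)$. Averaging $y_S$
one level at a time shows that
\[
 \sum_{V'}|y_S(V')-\bar y(V')|\le\sum_V\dev(y_S,V)\le2\Phi(W)+\sum_V\mart(V).
\]
Here $V'$ ranges over the subintervals exactly $d$ levels below $W$, and $V$ over those fewer than $d$ levels
below. By (A) we have $\langle y_S,e_W\rangle=\langle y_S,e_W\rangle-\langle\bar y,e^\circ_W\rangle$. An
interval $V'$ on which the two functions are constant and equal contributes at most
$E\,|y_S(V')-\bar y(V')|$. Each of the at most $H$ others contributes at most $2E\,\bar y(V')$ more. As
$HN^{-d}=O(1/L)$,
\[
 \langle y_S,e_W\rangle\le E\Big(2\Phi(W)+\sum_V\mart(V)+O\big(y(W)/L\big)\Big).
\]
Property (A) also gives $\langle y_S,e_W\rangle\le E\cdot y_S(W\setminus P_W)$. Take the better of the two
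bounds, sum over $W$, and apply Lemma~\ref{lem:protect}.
\end{proof}

\begin{lemma}\label{lem:intmoves}
The fractional moves can be replaced by integral moves, at most one per helper, while changing the supply by
$O(J)$ at each threshold.
\end{lemma}

\begin{proof}
First we decide on one move per helper. Divide the weights by $\eta$ and add an empty move, so that each
helper has total $1$. Form a matrix with a row for each dyadic subinterval of $T$ and a column for each move.
An entry is the change that the move causes in the number of slots in the subinterval. The columns have
$\ell_1$-norm at most some $\Gamma=O(L)$.

We round iteratively as in~\cite{BF81}. Preserve the total of each helper, and each row whose $\ell_1$-norm on
the fractional variables exceeds $2\Gamma$. A helper with a fractional variable has at least two of them. So
there are fewer equations than fractional variables, and we can go on until all variables are integral. Each
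row changes by at most $2\Gamma$. A suffix of $T$ is a union of $O(L)$ dyadic subintervals. After scaling
back, the supply has changed by $\eta\cdot O(L^2)=O(1)$, and each helper has a single move, of weight $\eta$.

Now treat each length $r$ separately. Sort its moves by the raised slot $a$ and cut them into groups of
$1/\eta$ consecutive moves, the last group possibly smaller. Do the same for the lowered slot $b$. The moves
are the edges of a bipartite graph on these groups, and the weights form a fractional matching that saturates
all full groups. Pick an integral matching that saturates all full groups. On each prefix of either order it
differs from the fractional one by at most $1$. The effect on the supply at $t$ is the number of moves with
$t-r\le a<t$ minus the number with $t\le b<t+r$. So it changes by at most $4$ for each length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
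Apply the moves of Lemma~\ref{lem:intmoves} to $z_0$ and call the result $z$. Moves preserve the number of bins
and the sum of the slots in each bin, and we have seen that all slots stay at least $-M/k$. All steps take
polynomial time. Finally,
\[
 F_x(t)-F_z(t)\le\tO(L/N)+O(J)=O(L/\log L).\qedhere
\]
\end{proof}

\appendix
\section*{Appendix A}

We derive Lemma~\ref{lem:integer} from Theorems~\ref{thm:HR} and~\ref{thm:round}.

\begin{proof}[Proof of Lemma~\ref{lem:integer}]
We may assume that $M$ is large. Scale so that the sizes are integers and the capacity is $M$. Compute a basic
solution of cost at most $OPT_f+1$ and buy its integral part. Let $x$ be the fractional part, which has at most
$M$ patterns, and consider only the items that are still unpacked.

Put $\sigma:=M/(k-2)$ and call an item \emph{small} if its size is at most $\sigma$. In each pattern, bundle
the small items greedily into \emph{containers} of size at most $2\sigma$, all but one of which have size more
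than $\sigma$. Use the other items and the containers as slots, and pad with zeros. This turns $x$ into a
collection of $k$-patterns.

Let $\omega(t)$ be the total weight of the containers of size at least $t$. Create a set of \emph{boxes} such
that exactly $\lceil\omega(t)\rceil$ of them have size at least $t$, for each integer $t\ge1$. Their number $n'$
is at most $kM$. We form an auxiliary instance with capacity $5\sigma$. It consists of the small items and, for
each box of size $c$, a \emph{blocker} of size $5\sigma-c$. The containers can be assigned fractionally to boxes
of at least their size, so this instance has LP value at most $n'$. Theorem~\ref{thm:HR} packs it into
$n'+O(L)$ bins. No two blockers share a bin. Hence all small items fit into the boxes, except for a set of total
size $O(\sigma L)$. We pack that set greedily into $O(L/\log L)$ bins of capacity $M$.

It remains to pack the boxes and the items that are not small. For $t\ge1$, at most $F_x(t)+1$ of these objects
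have size at least $t$. Theorem~\ref{thm:round} gives $z$ with $|z|\le|x|+1$ and $F_z\ge F_x-K$ for an integer
$K=O(L/\log L)$. Give the $K+1$ largest objects their own bins, and assign the others to the slots of $z$ by
Observation~\ref{obs:dom}. A bin without negative slots is then feasible. The number of negative slots is
$k|z|-F_z(0)\le k+K$. A bin with a negative slot holds objects of total size at most $2M$, and we repack them
greedily into $O(1)$ bins. Altogether we have used $OPT_f+O(L/\log L)$ bins.
\end{proof}

\end{document}
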